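\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Remark}{\medskip\noindent{\bf Remark.} }

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
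\newtheorem{cor}{Corollary}

\title{Self-similar statistical solutions of the $3$D Navier-Stokes equations and the decay of isotropic turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract.} In 1983, Foias and Temam expressed the
self-preservation hypothesis of von K\'arm\'an and Howarth in terms of
self-similar homogeneous statistical solutions of the Navier-Stokes
equations, and left open whether such solutions exist. We construct
them. Our measures are carried by smooth solutions of the unforced
equations in $\R^3$. They are invariant under translations, rotations,
reflections and the parabolic scaling, and they are mixing, so that
space averages coincide with ensemble averages. Their mean energy
decays exactly like $1/t$. The Taylor-scale Reynolds number can be any
positive number and, independently, the skewness of the velocity
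derivative can be any negative number. The main tool is the inviscid
Voigt model, with a regularizing length proportional to $\sqrt t$.
Solved backwards in time, it supplies a counterterm that cancels the
logarithmic divergence of the Duhamel integral for scale invariant
fields.

\vskip 0.25in

\noindent{\bf MSC:} 76D06, 76F05, 35Q30, 35C06, 60G55

\vskip 0.25in

\noindent{\bf Keywords:} homogeneous statistical solutions,
self-similarity, isotropic turbulence, Voigt regularization, invariant
measures.

\section{Introduction}

This work concerns the free decay of homogeneous turbulence. The
velocity $\bu(\bx,t)$ and the pressure $p(\bx,t)$ solve the unforced
three-dimensional Navier-Stokes equations (NSE)
\be
\label{nse}
\left\{\begin{array}{l}
\partial_t\bu-\nu\Delta\bu+\bu\cdot\nabla\bu+\nabla p=0,\\
\nabla\cdot\bu=0,
\end{array}\right.
\qquad \bx\in\R^3,\quad t>0,
\ee
with viscosity $\nu>0$. The velocity is random, and its law is
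invariant under translations, so it does not decay at infinity.

Von K\'arm\'an and Howarth \cite{KH} proposed that the correlations of
such a flow keep their shape during the decay. If this holds at all
scales, then the mean energy is proportional to $1/t$, the Taylor
microscale is $\sqrt{10\nu t}$, and the Reynolds number is constant;
see \cite{batchelor,SB}. The equations for the correlations are not
closed, and so this reasoning does not tell us whether any ensemble of
solutions of \eqref{nse} behaves in this way.

Homogeneous statistical solutions of the initial value problem were
constructed by Vishik and Fursikov, see \cite{VF}, and by Foias and
Temam \cite{FT80}. Isotropy was added in \cite{DFK}, and the local
energy inequality in \cite{basson}. In \cite{FT83}, Foias and Temam
introduced \emph{self-similar} homogeneous statistical solutions. These
are families of homogeneous measures $\mu^{\nu,\epsilon}$, indexed by
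the viscosity and the dissipation rate, which are permuted both by
changes of units and by the evolution. They showed that such families
correspond to stationary homogeneous statistical solutions of
\be
\label{rescaled}
\partial_s\bW-\tfrac12\bW-\tfrac12\by\cdot\nabla\bW-\Delta\bW
+\bW\cdot\nabla\bW+\nabla\pi=0,\qquad\nabla\cdot\bW=0.
\ee
The relation with the conventional theory of turbulence is developed in
\cite{FMT} and \cite[Chapter V]{fmrt}. The existence question was left
open there and, to our knowledge, has remained so.

Some care is needed in stating this question, because the bare
definition admits degenerate examples. Let $\phi(x_1,t)$ be a
homogeneous Gaussian solution of the heat equation with spectral density
$|k|e^{-2\nu k^2t}$. Then the parallel flow $(0,\phi,0)$ is self-similar
in law, and a random rotation makes it isotropic. However, the resulting
measure is not ergodic, each realization is one-dimensional, and the
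nonlinear term vanishes identically. A model of isotropic turbulence
should be ergodic in space as well as isotropic, and it should transfer
energy between scales.

The obstacle is that a nonzero self-similar ensemble satisfies
$\int_0^1\langle|\bu|^2\rangle\,dt=\infty$. Hence, however small it is,
it lies outside the class of Koch and Tataru \cite{KT}. Its natural
setting is $\dot B^{-1}_{\infty,\infty}$, where the initial value
problem is ill-posed \cite{BP}. The deterministic self-similar solutions
of \cite{JS} decay in space, and disappear when averaged over
translations. Recently, cascades through infinitely many scales have
been used to build smooth periodic solutions with very singular behavior
as $t\to0$, see \cite{CP,CDP,CH}. Those works do not address invariance
in law.

Our main result, Theorem \ref{main}, is the following. For any positive
$\nu$, $\gamma$ and $\sigma$, there is a homogeneous, isotropic,
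self-similar and mixing ensemble of smooth solutions of \eqref{nse} such
that, with $\bom=\nabla\times\bu$,
\be
\label{laws}
\langle|\bu|^2\rangle=\frac{\gamma\nu}{t},\qquad
\nu\langle|\nabla\bu|^2\rangle=\frac{\gamma\nu}{2t^2},\qquad
\langle\bom\cdot(\bom\cdot\nabla)\bu\rangle=\frac{\sigma\gamma}{t^3}.
\ee
There is no smallness assumption. The Taylor-scale Reynolds number is
$\sqrt{10\gamma/3}$, and the last identity says that the mean vortex
stretching is positive and can be prescribed.

Our construction uses the same filter as Ramos and Titi \cite{RT}. They obtain
stationary statistical solutions of the NSE from invariant measures of
the Voigt model, in which $\partial_t\bu$ is replaced by
$(I-\alpha^2\Delta)\partial_t\bu$. Their argument rests on two
properties of the filter $(I-\alpha^2\Delta)^{-1}$: it is bounded
uniformly in $\alpha$, and it differs from the identity by $O(\alpha^2)$
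on large scales. We use these properties with $\alpha^2$ proportional to
$t$, a choice that respects the scaling. The inviscid Voigt equation can
be solved backwards in time (cf.\ \cite{CLT}), and by the second
property it reproduces, at large scales, exactly the part of the Duhamel
integral that diverges as $t\to0$. Subtracting it, we obtain a
well-posed fixed point problem which commutes with all similarities of
$\R^3$. This carries an invariant measure of a simple auxiliary system
to a statistical solution of the NSE.

Several other ingredients are borrowed. Integrating some modes forwards
and others backwards is the Lyapunov-Perron method. Slow modulation of
two-dimensional flows as a source of large three-dimensional solutions
appears in \cite{CG}. Flows whose third component is a passive scalar
are classical, and were used to study energy transfer in \cite{BDL}. The
auxiliary system is a variant of the hard-core point processes of
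Mat\'ern \cite{matern}.

We do not claim that the measures obtained here attract other ensembles,
or that they have a Kolmogorov spectrum. In fact, our result shows that
self-similarity, isotropy and the Reynolds number do not determine the
statistics.

\section{Mathematical framework}

If $\bu$ solves \eqref{nse} with viscosity $1$, then
\be
\label{unu}
\bu^\nu(\bx,t)=\nu\,\bu(\bx,\nu t)
\ee
solves it with viscosity $\nu$. We therefore take $\nu=1$, unless stated
otherwise. Let $X$ and $Y$ be the Banach spaces of continuous vector
fields and matrix fields on $\R^3\times(0,\infty)$ with finite norms
\[
\|\bu\|_X=\sup\sqrt t\,|\bu(\bx,t)|,\qquad\|F\|_Y=\sup t\,|F(\bx,t)|.
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and set
$(\dv F)_i=\partial_jF_{ij}$ and
$\bu\odot\bw=\bu\otimes\bw+\bw\otimes\bu$.

Let $\mathbb P$ be the Leray-Helmholtz projector and $\cD=-\mathbb P\dv$.
For bounded $F$ and $\tau>0$, the meaning of $e^{\tau\Delta}\cD F$ is
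\be
\label{oseen}
e^{\tau\Delta}\cD F=-\dv e^{\tau\Delta}F
-\int_\tau^\infty\nabla\dv\dv e^{r\Delta}F\,dr=K_\tau*F.
\ee
This field is divergence free, and
\be
\label{dtau}
\partial_\tau(K_\tau*F)=(\nabla\dv-\Delta)e^{\tau\Delta}\dv F.
\ee
Formula \eqref{oseen} gives the usual bound
$|K_\tau(\bx)|\le C(\sqrt\tau+|\bx|)^{-4}$. From it and from
\eqref{dtau},
\be
\label{Kbounds}
\|K_\tau\|_1\le C\tau^{-1/2},\qquad
\|\partial_\tau K_\tau\|_1\le C\tau^{-3/2},\qquad
\int_{|\bx|\ge r}|K_\tau|\,d\bx\le\frac Cr.
\ee

We say that $\bu\in X$ is \emph{driven by} $F\in Y$ if it is divergence
free and
\be
\label{driven}
\bu(t)=e^{(t-t_0)\Delta}\bu(t_0)+\int_{t_0}^te^{(t-s)\Delta}\cD F(s)\,ds,
\qquad0<t_0<t.
\ee
A \emph{mild solution} is a field $\bu\in X$ driven by $\bu\otimes\bu$.
No condition is imposed at $t=0$. A mild solution with
$\|\bu(t_0)\|_\infty\le M$ is smooth for $t>t_0$, and satisfies
$|\nabla^m\partial_t^n\bu|\le C_{m,n}M(t-t_0)^{-m/2-n}$ when
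$t-t_0\le c_{m,n}M^{-2}$; see \cite[Section 4]{KNSS}. Consequently, if
$\|\bu\|_X\le M$ and $M\ge1$, then
\be
\label{smooth}
|\nabla^m\partial_t^n\bu(\bx,t)|\le C_{m,n}\,(M/\sqrt t)^{1+m+2n}.
\ee
Such a field solves \eqref{nse} classically, with
\be
\label{pressure}
\nabla p=\int_0^\infty\nabla\dv\dv e^{r\Delta}(\bu\otimes\bu)\,dr.
\ee

Let $\G$ be the group of similarities $\bx\mapsto\bb+\lambda O\bx$,
where $\bb\in\R^3$, $O\in O(3)$ and $\lambda>0$. An element
$g=(\bb,O,\lambda)$ acts on space-time by
$g(\bx,t)=(\bb+\lambda O\bx,\lambda^2t)$, and on fields by
\[
g\cdot\bu=\lambda^{-1}O\,(\bu\circ g^{-1}),\qquad
g\cdot F=\lambda^{-2}O\,(F\circ g^{-1})\,O^{T}.
\]
These actions preserve the norms of $X$ and $Y$, and the relation
\eqref{driven}. A left Haar measure on $\G$ is
$dm=\lambda^{-4}\,d\bb\,dO\,d\lambda$, where $dO$ has total mass one.
For questions of measure, spaces of continuous fields carry the topology
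of locally uniform convergence.

\section{Self-similar statistical solutions and their energy budget}

\begin{definition}
\label{sss}
An isotropic self-similar statistical solution is a Borel probability
measure $\mu$ on the space of continuous vector fields on
$\R^3\times(0,\infty)$ such that
\begin{enumerate}
\item[(1)] for some $M$, $\mu$-almost every $\bu$ is a mild solution with
$\|\bu\|_X\le M$;
\item[(2)] $\mu$ is invariant under $\G$.
\end{enumerate}
Averages with respect to $\mu$ are denoted by $\langle\cdot\rangle$. We
call $\mu$ mixing if
\[
\langle\Phi_1(\bu)\Phi_2(g\cdot\bu)\rangle\to
\langle\Phi_1\rangle\langle\Phi_2\rangle
\]
for all bounded Borel functionals $\Phi_1,\Phi_2$, as $g$ leaves every
compact subset of $\G$.
\end{definition}

A mixing measure is ergodic under the translations alone, and also under
the dilations alone. The next proposition shows that Definition
\ref{sss} provides the objects sought in \cite{FT83}.

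\begin{prop}
\label{budget}
Let $\mu$ be as in Definition \ref{sss}, with
$\gamma:=\langle|\bu(0,1)|^2\rangle>0$.
\begin{enumerate}
\item[(1)] The mean energy equation holds, and
$\langle|\bu|^2\rangle=\gamma/t$,
$\langle|\nabla\bu|^2\rangle=\gamma/(2t^2)$.
\item[(2)] The law $\mu_1$ of $\bu(\cdot,1)$ is a homogeneous and
isotropic stationary statistical solution of \eqref{rescaled}. That is,
\[
\int\big(\tfrac12\bW+\tfrac12\by\cdot\nabla\bW+\Delta\bW
-\bW\cdot\nabla\bW,\ \Psi'(\bW)\big)\,d\mu_1(\bW)=0
\]
whenever $\Psi(\bW)=\psi((\bW,\mathbf g_1),\dots,(\bW,\mathbf g_k))$,
where $\psi\in C^1(\R^k)$, the $\mathbf g_j\in C_c^\infty$ are divergence
free, and $(\cdot,\cdot)$ is the $L^2$ pairing. Moreover,
$\int|\nabla\bW(0)|^2d\mu_1=\frac12\int|\bW(0)|^2d\mu_1$.
\item[(3)] Let $\mu^{\nu,\epsilon}$ be the law of $\bu^\nu(\cdot,t)$ at
$t=\sqrt{\gamma\nu/(2\epsilon)}$. Its mean dissipation rate is
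$\epsilon$, and its image under $\bW\mapsto\xi\bW(\cdot/\lambda)$ is
$\mu^{\xi\lambda\nu,\,\xi^3\epsilon/\lambda}$, for all $\xi,\lambda>0$.
With $\epsilon(t)=\gamma\nu/(2t^2)$, the family $\mu^{\nu,\epsilon(t)}$
is a homogeneous statistical solution of \eqref{nse}.
\end{enumerate}
\end{prop}

\Proof By \eqref{smooth}, derivatives commute with averages. In
particular, the divergence of a homogeneous field that is bounded in
$C^1$ has zero average. Thus $\langle\bu\cdot(\bu\cdot\nabla\bu)\rangle=0$
and $\langle\bu\cdot\Delta\bu\rangle=-\langle|\nabla\bu|^2\rangle$. The
fields $p_k=\int_0^k\dv\dv e^{r\Delta}(\bu\otimes\bu)\,dr$ are
homogeneous and bounded in $C^1$, and $\nabla p_k\to\nabla p$ uniformly,
by \eqref{pressure}. Hence
$\langle\bu\cdot\nabla p\rangle=\lim_k\langle\dv(p_k\bu)\rangle=0$, and
\[
\frac12\frac d{dt}\langle|\bu|^2\rangle+\langle|\nabla\bu|^2\rangle=0.
\]
Invariance under dilations gives $\langle|\bu|^2\rangle=\gamma/t$, and
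(1) follows.

The field $\bW(\by,s)=e^{s/2}\bu(e^{s/2}\by,e^s)$ solves
\eqref{rescaled}, and has law $\mu_1$ for every $s$. Differentiating the
constant function $s\mapsto\langle\Psi(\bW(s))\rangle$, and using (1), we
obtain (2). Finally, with $\nu'=\xi\lambda\nu$,
\[
\xi\bu^\nu(\bx/\lambda,\xi t/\lambda)
=\nu'\lambda^{-1}\bu(\bx/\lambda,\nu't/\lambda^2),
\]
and this field has the law of $\bu^{\nu'}$. Comparing dissipation rates
gives the scaling rule in (3). The measures $\mu^{\nu,\epsilon(t)}$ are
the time marginals of an ensemble of classical solutions, so they satisfy
the Liouville equation, and the energy equation holds by (1).
$\quad\Box$

\section{The Voigt correction of the Duhamel formula}

For $F\in Y$, the Duhamel integral
\[
\cS F(t)=\int_0^te^{(t-s)\Delta}\cD F(s)\,ds
\]
may diverge logarithmically at $s=0$. Let $L\ge2$, and consider the Voigt
filter with length $\alpha(s)=L\sqrt s$,
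\be
\label{filter}
J_s=(I-L^2s\Delta)^{-1}=\int_0^\infty e^{-r}e^{rL^2s\Delta}\,dr.
\ee
The inviscid Voigt equation
$(I-\alpha(t)^2\Delta)\partial_t\mathbf G=\cD F$, with
$\mathbf G(\infty)=0$, has the solution
$\mathbf G(t)=-\int_t^\infty J_s\cD F(s)\,ds$. Formally, we take
$\mathbf G(0)$ as the initial datum in the Duhamel formula. This leads to
the definition
\be
\label{Tdef}
\cT F(t)=\int_0^\infty\Big(\mathbf 1_{s<t}\,e^{(t-s)\Delta}
-e^{t\Delta}J_s\Big)\cD F(s)\,ds=\int_0^\infty k_{t,s}*F(s)\,ds,
\ee
where
\[
k_{t,s}=\mathbf 1_{s<t}K_{t-s}-j_{t,s},\qquad
j_{t,s}=\int_0^\infty e^{-r}K_{t+rL^2s}\,dr.
\]
The two terms in \eqref{Tdef} need not be integrable separately.

\begin{lemma}
\label{Tlemma}
With $C$ independent of $L$, we have
\be
\label{jbound}
\|j_{t,s}\|_1\le C(t+L^2s)^{-1/2},\qquad
\int_{|\bx|\ge r}|k_{t,s}|\,d\bx\le\frac Cr,
\ee
\be
\label{kbound}
\|k_{t,s}\|_1\le C\left\{\begin{array}{ll}
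L^2s\,t^{-3/2},&s\le t/2,\\
(t-s)^{-1/2},&s<t,\\
L^{-1}s^{-1/2},&s>t.
\end{array}\right.
\ee
The operator $\cT:Y\to X$ commutes with $\G$, its norm is at most
$C\log L$, and $\cT F$ is driven by $F$. If $\|F\|_Y\le M_0$ and
$t^{3/2}|\dv F|\le M_1$, then
\be
\label{interp}
\|\cT F\|_X\le CL^2\sqrt{M_0M_1}.
\ee
\end{lemma}

\Proof Since $t+rL^2s\ge\min(1,r)(t+L^2s)$, the bounds \eqref{jbound}
follow from \eqref{Kbounds}. So do the last two cases of \eqref{kbound}.
For $s<t$,
\be
\label{cancel}
k_{t,s}=-\int_0^\infty e^{-r}\int_{t-s}^{t+rL^2s}\partial_\tau K_\tau\,d\tau\,dr.
\ee
If $s\le t/2$, the inner interval has length $(1+rL^2)s$ and lies in
$[t/2,\infty)$. This gives the first case. Splitting at $s=t/L^2$ and
$s=t$, we find
\be
\label{kint}
\sqrt t\int_0^\infty\|k_{t,s}\|_1\frac{ds}s\le C\log L.
\ee
The identity
$k_{t,s}-e^{(t-t_0)\Delta}k_{t_0,s}=\mathbf 1_{t_0\le s<t}K_{t-s}$ gives
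\eqref{driven}, and hence also the continuity of $\cT F$. The operator
commutes with $\G$ because \eqref{filter} involves $s$ only through
$s\Delta$.

Under the last hypothesis, \eqref{dtau} and \eqref{Kbounds} yield
\[
\|\partial_\tau K_\tau*F(s)\|_\infty
\le C\min\big(M_0s^{-1}\tau^{-3/2},\,M_1s^{-3/2}\tau^{-1}\big)
\le C\sqrt{M_0M_1}\,(s\tau)^{-5/4}.
\]
Integrating from $\tau$ to $\infty$, we get
$\|K_\tau*F(s)\|_\infty\le C\sqrt{M_0M_1}\,s^{-5/4}\tau^{-1/4}$.
Therefore, using \eqref{cancel} when $s\le t/2$, the norm
$\|k_{t,s}*F(s)\|_\infty$ is at most $C\sqrt{M_0M_1}\,s^{-5/4}$ times
\[
L^2s\,t^{-5/4}\ \ (s\le t/2),\qquad(t-s)^{-1/4}\ \ (t/2<s<t),\qquad
t^{-1/4}\ \ (s>t).
\]
Integration in $s$ proves \eqref{interp}. $\quad\Box$

\section{Approximate solutions and their stability}

We first choose a family of periodic solutions. An overline denotes the
mean over $\mathbb T^2=(\R/2\pi\mathbb Z)^2$. For $\beta\ge0$, let
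\[
\psi=\sin x_1\sin x_2,\qquad
\bv=\beta e^{-2t}(\partial_2\psi,-\partial_1\psi),\qquad
P=\tfrac14\beta^2e^{-4t}(\cos2x_1+\cos2x_2),
\]
and let $\theta=\theta_\beta$ be the periodic solution of
\be
\label{scalar}
\partial_t\theta+\bv\cdot\nabla\theta=\Delta\theta,\qquad
\theta(\cdot,0)=\sin x_1.
\ee
For every $A$, the field $\bU=(v_1,v_2,A\theta)$ solves \eqref{nse} with
pressure $P$, and has zero mean. The energy estimate
\[
\tfrac12\tfrac d{dt}\|\theta\|_{H^m}^2+\|\theta\|_{H^m}^2
\le C_m\beta e^{-2t}\|\theta\|_{H^m}^2
\]
shows that every space-time derivative of $\theta$ is $O(e^{-t})$,
uniformly for bounded $\beta$. We define
\[
I_0(\beta)=\int_0^\infty\overline{\theta^2}\,dt,\qquad
I_1(\beta)=-\int_0^\infty t^2\,
\overline{\partial_i\theta\,\partial_j\theta\,\partial_iv_j}\,dt.
\]

\begin{lemma}
\label{cell}
The functions $I_0$ and $I_1$ are continuous, $0<I_0\le1/4$, $I_1(0)=0$,
and $I_1(\beta)/I_0(\beta)\to\infty$ as $\beta\to\infty$.
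\end{lemma}

\Proof Only the last assertion needs proof, since
$\overline{\theta^2}\le\frac12e^{-2t}$ and $\theta$ depends smoothly on
$\beta$. From \eqref{scalar},
\[
\tfrac12\tfrac d{dt}\overline{\theta^2}=-\overline{|\nabla\theta|^2},\qquad
\tfrac12\tfrac d{dt}\overline{|\nabla\theta|^2}+\overline{|\Delta\theta|^2}
=-\overline{\partial_i\theta\,\partial_j\theta\,\partial_iv_j}.
\]
Two integrations by parts in time give
$I_1=\int_0^\infty t^2\,\overline{|\Delta\theta|^2}\,dt-\frac12I_0$. It
is thus enough to show that $\int_1^6\overline{|\Delta\theta_\beta|^2}\,dt\to\infty$.

Let $D=(0,\pi)^2$ and $n_\beta(t)=\int_D\theta_\beta$. The field $\bv$ is
tangent to $\partial D$. By uniqueness, $\theta$ is odd in $x_1$ and even
in $x_2$. So $\theta=0$ on the vertical sides of $D$, and
$\partial_2\theta=0$ on the horizontal sides. Hence
\be
\label{mass}
\int_D\partial_2^2\theta_\beta=0,\qquad
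n_\beta'=\int_D\partial_1^2\theta_\beta.
\ee
By the maximum principle, $\theta\ge0$ for $0\le x_1\le\pi$. On
$\partial D$, the function $\psi$ vanishes and its outer normal
derivative is nonpositive. Since $\bv\cdot\nabla\psi=0$, Green's formula
gives $\frac d{dt}\int_D\theta\psi\ge-2\int_D\theta\psi$. Therefore
$n_\beta(t)\ge\int_D\theta\psi\ge\pi e^{-2t}$. On the other hand,
$n_\beta(t)\le4\pi^2e^{-t}$, so that
\be
\label{drop}
n_\beta(1)-n_\beta(6)\ge\pi e^{-2}-4\pi^2e^{-6}>0.
\ee

Suppose that the claim fails. Then $\theta_\beta\rightharpoonup\Theta$
weakly in $L^2(1,6;H^2(\mathbb T^2))$ along a sequence $\beta\to\infty$.
Dividing \eqref{scalar} by $\beta$, we find
$\partial_2\psi\,\partial_1\Theta-\partial_1\psi\,\partial_2\Theta=0$.
For almost every $t$, the continuous function $\Theta(t)$ is therefore
constant on streamlines. For $0<c<1$, the set $D\cap\{\psi=c\}$ is a
single streamline, symmetric under $x_1\leftrightarrow x_2$. Thus
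$\Theta$ has this symmetry in $D$, and \eqref{mass} gives
\[
n_\beta(6)-n_\beta(1)\to\int_1^6\!\!\int_D\partial_1^2\Theta
=\int_1^6\!\!\int_D\partial_2^2\Theta=0.
\]
This contradicts \eqref{drop}. $\quad\Box$

\medskip

From now on we fix $\beta_*>0$, take $L$ large, and assume that
\be
\label{range}
0\le\beta\le\beta_*,\qquad1\le A\le(\log L)^{2/3}.
\ee
Constants may depend on $\beta_*$. The symbol $L^{o(1)}$ denotes a bound
of the form $C_\eta L^\eta$, valid for every $\eta>0$. All bounds are
uniform in \eqref{range}, and in the configurations $\Pi$ introduced
below. We set
\[
R=L^7,\qquad T=12\log L,\qquad
Q_0=\{|\bx|\le R\}\times[L^{-12},T].
\]

Next we localize $\bU$ to $Q_0$. Multiplying by a spatial cutoff would
destroy the balance between the linear and the nonlinear terms. Instead,
we advance time near the edge of the ball, until the solution has
decayed. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$
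and to $1$ on $[1,\infty)$, and put
\[
\tau(\bx)=T\chi\big(1+L^{-6}(|\bx|-R)\big),\qquad\zeta(s)=\chi(T-s).
\]
The periodic antisymmetric matrix
$\Phi_{ij}=\Delta^{-1}(\partial_jU_i-\partial_iU_j)$ satisfies
$\dv\Phi=\bU$. Define
\[
(\Phi_0,P_0)(\bx,t)=\chi(L^{12}t-1)\,(\zeta\Phi,\zeta P)(\bx,t+\tau(\bx)),
\qquad\bV_0=\dv\Phi_0,
\]
\[
E_0=\partial_t\Phi_0-\nabla\bV_0+\bV_0\otimes\bV_0+P_0I.
\]

\begin{lemma}
\label{patch}
The fields $\bV_0$ and $E_0$ are smooth and supported in $Q_0$, and
$\bV_0$ is driven by $\bV_0\otimes\bV_0-E_0$. We have $\bV_0=\bU$ for
$|\bx|\le R-L^6$ and $2L^{-12}\le t\le T-1$. Moreover,
\be
\label{patchbounds}
|\nabla^m\bV_0|\le C_mAe^{-t},\qquad t|E_0|\le CA^2,\qquad
t^{3/2}|\dv E_0|\le CA^2TL^{-6}.
\ee
\end{lemma}

\Proof The field $\bV_0$ is divergence free because $\Phi_0$ is
antisymmetric, and
\be
\label{divE}
\dv E_0=\partial_t\bV_0-\Delta\bV_0+\dv(\bV_0\otimes\bV_0)+\nabla P_0.
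\ee
Applying $\mathbb P$ gives \eqref{driven}. All derivatives of $\Phi$ and
$P$ are $O(Ae^{-t})$, and $|\nabla^m\tau|\le C_mTL^{-6}$ for $m\ge1$.
Also, $t\,\partial_t\chi(L^{12}t-1)$ is bounded. This proves the first
two estimates.

For $t\le2L^{-12}$, we have $|\dv E_0|\le CA^2L^{12}$, which gives the
third. For $t\ge2L^{-12}$, expand \eqref{divE} by the chain rule. The
terms containing a derivative of $\tau$ are $O(A^2TL^{-6}e^{-t})$. The
others add up to $\zeta'\bU+(\zeta^2-\zeta)\bU\cdot\nabla\bU$, evaluated
at $(\bx,t+\tau)$. This vanishes unless $t+\tau\ge T-1$, and so it is
$O(A^2e^{-t/2}e^{-T/2})=O(A^2L^{-6}e^{-t/2})$. $\quad\Box$

\medskip

For a closed set $Q$, let $X(Q)$ be the space of continuous vector fields
on $Q$ with finite norm $\sup_Q\sqrt t\,|\bw|$. On $X(Q_0)$ we consider
the operator $\cL_0\bw=\cS(\bV_0\odot\bw)|_{Q_0}$. A direct estimate of
this Volterra operator would give a resolvent bound of the form
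$e^{CA^2}$. We shall need $A^2$ to be an arbitrarily large multiple of
$\log L$, so it is essential to do better.

\begin{lemma}
\label{single}
The operator $I-\cL_0$ is invertible on $X(Q_0)$, and
$\|(I-\cL_0)^{-1}\|\le L^{o(1)}$.
\end{lemma}

\Proof Since $\cL_0$ is a Volterra operator on a bounded interval, with
kernel bounded by $CA(t-s)^{-1/2}$, its spectral radius is zero. So
$I-\cL_0$ is invertible, and by density it suffices to estimate
$(I-\cL_0)^{-1}\bh$ for smooth $\bh$ of norm one. Put $F=\bV_0\odot\bh$.
Then $(I-\cL_0)^{-1}\bh=\bh+\bz|_{Q_0}$, where
\be
\label{zeq}
\bz=\cS(\bV_0\odot\bz+F)\qquad\mbox{on }\R^3\times[0,T].
\ee
Fix $p>3$. As $F$ and $\bV_0$ are smooth with compact support, $\bz$ is
smooth, divergence free, and has all its derivatives in $L^p$. The field
$\bV_0\cdot\nabla\bz-\bz\cdot\nabla\bV_0$ is divergence free. Hence
\[
\partial_t\bz-\Delta\bz+\bV_0\cdot\nabla\bz
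=(I-2\mathbb P)(\bz\cdot\nabla\bV_0)+\dv\tilde F,\qquad\bz(0)=0,
\]
where $\tilde F$ is obtained by applying $-\mathbb P$ to the columns of
$F$. We multiply by $|\bz|^{p-2}\bz$ and integrate. The transport term
vanishes, and the viscous term controls $\int|\bz|^{p-2}|\nabla\bz|^2$.
Since $\mathbb P$ is bounded on $L^p$, Young's inequality gives
\[
\frac d{dt}\|\bz\|_p^2\le C_p\|\nabla\bV_0\|_\infty\|\bz\|_p^2+C_p\|F\|_p^2.
\]
By \eqref{patchbounds}, $\int_0^T\|\nabla\bV_0\|_\infty\,dt\le CA$, and
$|F|\le CAt^{-1/2}\mathbf 1_{Q_0}$. Therefore
\[
\sup_{t\le T}\|\bz(t)\|_p\le C_p\,e^{C_pA}R^{3/p}(\log L)^{1/2}.
\]
Returning to \eqref{zeq}, and using
$\|K_\tau\|_{p'}\le C_p\tau^{-1/2-3/(2p)}$, we obtain
\[
\|\bz(t)\|_\infty\le CA+C_pA\int_0^t(t-s)^{-\frac12-\frac3{2p}}\|\bz(s)\|_p\,ds
\le L^{21/p+o(1)},
\]
because $A=o(\log L)$. Since $T=L^{o(1)}$ and $p$ is arbitrary, the lemma
follows. $\quad\Box$

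\medskip

We now place copies of $\bV_0$ at many positions and scales.

\begin{definition}
A set $\Pi\subset\G$ is admissible if any two distinct elements
$(\bb,O,\lambda)$ and $(\bb',O',\lambda')$ of $\Pi$ with
$\lambda\le\lambda'\le L^8\lambda$ satisfy $|\bb-\bb'|>3R\lambda'$.
\end{definition}

This property is preserved by left multiplication. Let $\Pi$ be
admissible, and write $Q_g=gQ_0$. If $g\ne g'$ belong to $\Pi$, and
$(\bx,t)\in Q_g$, $(\by,s)\in Q_{g'}$, then
\be
\label{separation}
s\le L^{-3}t,\qquad\mbox{or}\qquad s\ge L^3t,\qquad\mbox{or}\qquad
|\bx-\by|\ge L^3\sqrt t.
\ee
Indeed, if $\lambda'<L^{-8}\lambda$, then
$s\le T\lambda'^2\le TL^{-4}t$. The case $\lambda'>L^8\lambda$ is
symmetric. In the remaining case,
$|\bx-\by|\ge R\lambda\ge L^7\sqrt{t/T}$.

In particular, the sets $Q_g$, $g\in\Pi$, are disjoint. They form a
locally finite family, since those which meet a given compact set have
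$\lambda$ in a compact interval and $\bb$ in a bounded set. Define
\[
\bV=\sum_{g\in\Pi}g\cdot\bV_0,\qquad E=\sum_{g\in\Pi}g\cdot E_0.
\]
The supports being disjoint, Lemma \ref{patch} and dominated convergence
show that $\bV$ is driven by $\bV\otimes\bV-E$. By \eqref{patchbounds}
and \eqref{interp},
\be
\label{Vbounds}
t^{(m+1)/2}|\nabla^m\bV|\le C_mA,\qquad\|E\|_Y\le CA^2,\qquad
\|\cT E\|_X\le L^{-1+o(1)}.
\ee

\begin{lemma}
\label{linear}
Let $\cL\bw=\cT(\bV\odot\bw)$. For large $L$, the operator $I-\cL$ is
invertible on $X$, and $\|(I-\cL)^{-1}\|\le L^{o(1)}$.
\end{lemma}

\Proof Let $Q=\bigcup_{g\in\Pi}Q_g$. The field $\cL\bw$ depends only on
$\bw|_Q$, and its norm is at most $CA\log L\,\|\bw\|_{X(Q)}$. It is
therefore enough to invert $I-\cL$ on $X(Q)$. On this space, define
$\cL_{\rm d}$ by
\[
\cL_{\rm d}\bw=\cS\big((g\cdot\bV_0)\odot\bw\big)\qquad\mbox{on }Q_g.
\]
This is a direct sum of isometric copies of $\cL_0$, so
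$\|(I-\cL_{\rm d})^{-1}\|\le L^{o(1)}$, by Lemma \ref{single}. The result
follows by a Neumann series once we show that
\be
\label{offdiag}
\|\cL-\cL_{\rm d}\|_{X(Q)\to X(Q)}\le L^{-1/2+o(1)}.
\ee

Let $\|\bw\|_{X(Q)}\le1$ and $(\bx,t)\in Q_g$. By invariance, we may
assume that $g$ is the identity. At the point $(\bx,t)$,
\[
\cL\bw-\cL_{\rm d}\bw=-\int_0^Tj_{t,s}*(\bV_0\odot\bw)(s)\,ds
+\cT\big((\bV-\bV_0)\odot\bw\big).
\]
By \eqref{jbound}, $\sqrt t$ times the first term is bounded by
\[
CA\sqrt t\int_0^Tt^{-1/4}(L^2s)^{-1/4}s^{-1/2}\,ds\le CA\sqrt T\,L^{-1/2}.
\]
In the second term, the source has $Y$-norm at most $CA$, and
\eqref{separation} holds on its support. We use \eqref{kbound} for
$s\le L^{-3}t$ and for $s\ge L^3t$, and the tail estimate in
\eqref{jbound} for the remaining $s$. Thus $\sqrt t$ times the second
term is bounded by $CA(L^{-1}+L^{-5/2}+L^{-3}\log L)$. This proves
\eqref{offdiag}. $\quad\Box$

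\begin{prop}
\label{exact}
Let $L$ be large, assume \eqref{range}, and let $\Pi$ be admissible.
There is a unique $\bw\in X$ such that $\|\bw\|_X\le L^{-1/2}$ and
\be
\label{fixed}
\bw=\cT(\bV\odot\bw+\bw\otimes\bw+E).
\ee
The field $\bu_\Pi=\bV+\bw$ has the following properties.
\begin{enumerate}
\item[(1)] It is a mild solution, $\|\bu_\Pi\|_X\le CA$, and
$\|\bu_\Pi(1)-\bV(1)\|_{C^1}\le L^{-1/4+o(1)}$.
\item[(2)] $\bu_{g\Pi}=g\cdot\bu_\Pi$ for every $g\in\G$.
\item[(3)] Fix $L$, and let $(\Pi,A,\beta)$ vary. If the corresponding
pairs $(\bV_n,E_n)$ converge locally uniformly to such a pair $(\bV,E)$,
then the solutions converge locally uniformly with all their derivatives.
\end{enumerate}
\end{prop}

\Proof Equation \eqref{fixed} is equivalent to
$\bw=(I-\cL)^{-1}\cT(\bw\otimes\bw+E)$. By Lemmas \ref{Tlemma} and
\ref{linear}, and by \eqref{Vbounds}, on the ball of radius $L^{-1/2}$
the right-hand side has norm at most $L^{-1+o(1)}$ and Lipschitz constant
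at most $L^{-1/2+o(1)}$. Hence it has a unique fixed point there.

The field $\bV$ is driven by $\bV\otimes\bV-E$, and $\bw$ is driven by
$\bV\odot\bw+\bw\otimes\bw+E$. Their sum is therefore a mild solution. By
\eqref{smooth} and \eqref{Vbounds}, $\|\nabla^2\bw(1)\|_\infty\le CA^3$,
and (1) follows from
$\|\nabla\bw\|_\infty^2\le C\|\bw\|_\infty\|\nabla^2\bw\|_\infty$. Item
(2) is a consequence of uniqueness, since $\cT$ commutes with $\G$.

In (3), by \eqref{smooth}, every subsequence of the solutions has a
further subsequence converging locally uniformly, with all derivatives,
to some $\tilde\bu$. We have $\|\tilde\bu-\bV\|_X\le L^{-1/2}$. The
sources in \eqref{fixed} are bounded in $Y$ and converge pointwise. By
\eqref{kint} and dominated convergence, $\tilde\bu-\bV$ solves
\eqref{fixed}. Uniqueness identifies the limit. $\quad\Box$

\section{Invariant measures and self-similar decay for the $3$D
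Navier-Stokes equations}

It remains to choose $\Pi$ at random, with an invariant law. Let $\Xi$ be
a Poisson process on $\G$ with intensity $\rho\,m$, where
\[
\rho=(288\pi R^3\log L)^{-1}.
\]
For $g=(\bb,O,\lambda)$, let
\[
N_g=\{(\bb',O',\lambda'):\ \lambda\le\lambda'\le L^8\lambda,\
|\bb-\bb'|\le3R\lambda'\}.
\]
We define $\Pi$ as the set of $g\in\Xi$ such that $N_g$ contains no other
point of $\Xi$. Then $\Pi$ is admissible, and replacing $\Xi$ by $g\Xi$
replaces $\Pi$ by $g\Pi$. Since
\[
m(N_g)=\int_\lambda^{L^8\lambda}\frac{4\pi}3(3R\lambda')^3\,
\frac{d\lambda'}{\lambda'^4}=288\pi R^3\log L=\rho^{-1},
\]
the Mecke equation \cite[Theorem 4.1]{LP} gives, for $\varphi\in L^1(m)$,
\be
\label{campbell}
\mathbb E\sum_{g\in\Pi}\varphi(g)
=\rho\int_\G\varphi(g)\,e^{-\rho m(N_g)}\,dm(g)
=\frac\rho e\int_\G\varphi\,dm.
\ee
Notice that a point can be removed only by a larger one. This is why the
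separation of scales costs only a factor $\log L$ in the density.

We consider the two local quantities
\[
q_2(\bu)=|\bu|^2,\qquad q_6(\bu)=\bom\cdot(\bom\cdot\nabla)\bu.
\]
They satisfy $q_n(g\cdot\bu)=\lambda^{-n}q_n(\bu)\circ g^{-1}$.

\begin{prop}
\label{measure}
Let $L$ be large, and assume \eqref{range}. The law $\mu$ of $\bu_\Pi$ is
a mixing isotropic self-similar statistical solution. For fixed $L$, the
averages $\mathcal E=\langle q_2(\bu)(0,1)\rangle$ and
$\mathcal Z=\langle q_6(\bu)(0,1)\rangle$ are continuous in $(A,\beta)$.
With $\kappa=(432e\log L)^{-1}$, we have
\be
\label{averages}
\mathcal E=\kappa A^2I_0(\beta)+o(1),\qquad
\mathcal Z=\kappa A^2I_1(\beta)+o(1),
\ee
as $L\to\infty$, uniformly in \eqref{range}.
\end{prop}

\Proof The pair $(\bV,E)$ is a measurable function of $\Xi$. For fixed
$\Xi$, it depends continuously on $(A,\beta)$. By Proposition
\ref{exact}(3), the same is true of $\bu_\Pi$. So $\mu$ is well defined,
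and the averages are continuous, by \eqref{smooth} and dominated
convergence. The law of $\Xi$ is invariant under left multiplication.
Hence Proposition \ref{exact}(1) and (2) give the conditions of
Definition \ref{sss}.

Any bounded function of $\Xi$ can be approximated in mean square by
bounded functions of $\Xi\cap\mathcal K$, with $\mathcal K\subset\G$
compact. If $g\notin\mathcal K\mathcal K^{-1}$, then $\mathcal K$ and
$g^{-1}\mathcal K$ are disjoint, so $\Xi\cap\mathcal K$ and
$(g\Xi)\cap\mathcal K$ are independent. Thus $\Xi$ is mixing and, by
Proposition \ref{exact}(2), so is $\mu$.

Let $n\in\{2,6\}$. By Proposition \ref{exact}(1) and \eqref{Vbounds}, we
have $|q_n(\bu_\Pi)-q_n(\bV)|\le L^{-1/4+o(1)}$ at $t=1$. Because the
supports are disjoint, $q_n(\bV)=\sum_{g\in\Pi}q_n(g\cdot\bV_0)$. We apply
\eqref{campbell}, and change variables to $\by=-O^T\bb/\lambda$ and
$s=\lambda^{-2}$. This yields
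\[
\mathbb E\,q_n(\bV)(0,1)=\frac\rho{2e}\int_0^\infty s^{n/2-1}
\int_{\R^3}q_n(\bV_0)(\by,s)\,d\by\,ds.
\]
Both $q_n(\bV_0)$ and $q_n(\bU)$ are $O(A^3e^{-2s})$. By Lemma
\ref{patch} and the periodicity of $\bU$,
\[
\Big|\int_{\R^3}q_n(\bV_0)\,d\by-\frac{4\pi}3R^3\,\overline{q_n(\bU)}\Big|
\le CA^3e^{-2s}R^3\Big(L^{-1}+\mathbf 1_{s\notin[2L^{-12},\,T-1]}\Big).
\]
Since $\frac\rho{2e}\cdot\frac{4\pi}3R^3=\kappa$, we conclude that
\[
\langle q_n(\bu)(0,1)\rangle
=\kappa\int_0^\infty s^{n/2-1}\,\overline{q_n(\bU)}\,ds+o(1).
\]
Now $q_2(\bU)=A^2\theta^2+|\bv|^2$, and the contribution of $|\bv|^2$ is
$\kappa\beta^2/8=o(1)$. The horizontal vorticity of $\bU$ is
$A(\partial_2\theta,-\partial_1\theta)$, which is orthogonal to
$\nabla\theta$. As $\nabla\bv$ has zero trace, it follows that
$q_6(\bU)=-A^2\partial_i\theta\,\partial_j\theta\,\partial_iv_j$. This
proves \eqref{averages}. $\quad\Box$

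\medskip

We can now state and prove the main theorem.

\begin{thm}
\label{main}
Let $\gamma>0$ and $\sigma>0$. There is a mixing isotropic self-similar
statistical solution $\mu$ such that, for every $\nu>0$, the smooth
solutions $\bu^\nu$ of \eqref{nse} given by \eqref{unu} satisfy the three
identities \eqref{laws} at every $\bx\in\R^3$ and $t>0$.
\end{thm}

\Proof By Lemma \ref{cell}, we can choose $\beta_*$ with
$I_1(\beta_*)>\sigma I_0(\beta_*)$. For
$(a,\beta)\in[\frac12,2]\times[0,\beta_*]$, define $A>0$ by
\[
\kappa A^2I_0(\beta)=a\gamma.
\]
Then $A$ is comparable to $\sqrt{\log L}$, so \eqref{range} holds for
large $L$. By Proposition \ref{measure}, the functions
\[
\mathcal E-\gamma=(a-1)\gamma+o(1),\qquad
\mathcal Z-\sigma\mathcal E
=a\gamma\Big(\frac{I_1(\beta)}{I_0(\beta)}-\sigma\Big)+o(1)
\]
are continuous on this rectangle, and the errors are uniform. Fix $L$
large. The first function is negative for $a=\frac12$ and positive for
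$a=2$. The second is negative for $\beta=0$ and positive for
$\beta=\beta_*$. By the Poincar\'e-Miranda theorem, they have a common
zero. The corresponding measure has $\mathcal E=\gamma$ and
$\mathcal Z=\sigma\gamma$.

Invariance under $\G$ now gives
$\langle q_6(\bu)\rangle=\sigma\gamma/t^3$. Together with Proposition
\ref{budget}(1), this is \eqref{laws} for $\nu=1$. The general case
follows from \eqref{unu}. $\quad\Box$

\begin{cor}
For every $\gamma>0$, equation \eqref{rescaled} has a continuum of
mutually singular stationary statistical solutions which are homogeneous,
isotropic, mixing under translations, and have mean square velocity
$\gamma$. Each of them generates a self-similar family
$\mu^{\nu,\epsilon}$ as in Proposition \ref{budget}(3).
\end{cor}

\Proof We apply Proposition \ref{budget} to the measures of Theorem
\ref{main}. By the ergodic theorem, the space average of $q_6(\bW)$
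equals $\sigma\gamma$ for $\mu_1$-almost every $\bW$. Hence different
values of $\sigma$ give mutually singular measures. $\quad\Box$

\Remark For a homogeneous isotropic field, one has
$\langle|\nabla\bu|^2\rangle=15\langle(\partial_1u_1)^2\rangle$ and
$\langle q_6(\bu)\rangle=-\frac{35}2\langle(\partial_1u_1)^3\rangle$; see
\cite{batchelor,betchov}. For the solutions of Theorem \ref{main}, the
Taylor microscale is thus $\sqrt{10\nu t}$, and the Reynolds number and
the skewness are
\[
{\rm Re}_\lambda=\sqrt{\frac{10\gamma}3},\qquad
\frac{\langle(\partial_1u_1)^3\rangle}{\langle(\partial_1u_1)^2\rangle^{3/2}}
=-\frac{2\cdot30^{3/2}}{35}\,\frac\sigma{\sqrt\gamma}.
\]
Therefore, every positive Reynolds number and every negative skewness
occur together in an exactly self-preserving isotropic decay.

\end{document}
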